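\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}

\begin{document}
\title[Concentration in Paley--Wiener spaces]{Concentration in Paley--Wiener spaces: \\ The sharp inequality for all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<p<\infty$. We prove that among all sets of a given measure, the intervals, and only the intervals, can carry the largest fraction of the $L^p$ integral of a function of exponential type at most $\pi$. The extremal function is unique, and both it and the best constant are given by the Riemann map onto an explicit domain. In particular, a set of measure $1$ carries at most half of the $L^1$ norm, which gives the exact threshold in Logan's recovery theorem. The same method yields the sharp $L^p$ Remez inequality on the circle.
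\end{abstract}
\maketitle

\section{Introduction}

In 1993, H\"ormander and Bernhardsson \cite{HB} found that $\mathscr C_1=0.54092882\ldots$. Here $\mathscr C_p$ is the best constant in
\[ |f(0)|^p\le \mathscr C_p\|f\|_p^p,\qquad f\in PW^p, \]
and $PW^p$, $0<p<\infty$, is the space of entire functions of exponential type at most $\pi$ that belong to $L^p(\R)$. The extremal functions were understood only recently. Bondarenko, Ortega-Cerd\`a, Radchenko, and Seip \cite{BORS1} proved that for $p=1$ the positive zeros are $\ell^2$ close to the numbers $n+\frac12$, and they went on to identify the function in \cite{BORS2}. Following \cite{BCOS,BOS}, Ortega-Cerd\`a, Radchenko, and Seip \cite{ORS} described the extremal function for every $p$ by means of a conformal map.

Point evaluation is the infinitesimal case of a basic question of time--frequency localization: how much of the mass of a band-limited function can lie on a set of given size? Set
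\[ \Lambda_p(E)\coloneqq\sup\Big\{\int_E|f(x)|^p\,dx:\ f\in PW^p,\ \|f\|_p=1\Big\},\qquad \lambda_p(m)\coloneqq\Lambda_p\big([-\tfrac m2,\tfrac m2]\big), \]
so that $\lambda_p(m)/m\to\mathscr C_p$ as $m\to0$. Our main result answers this question for all $p$ and all sizes.

\begin{theorem}\label{thm:main}
Let $0<p<\infty$ and $0<m<\infty$. If $E\subset\R$ is measurable and $|E|\le m$, then
\begin{equation}\label{eq:main} \int_E|f(x)|^p\,dx\le\lambda_p(m)\|f\|_p^p \end{equation}
for every $f$ in $PW^p$. There is an even function $\varphi_{p,m}$ with $\varphi_{p,m}(0)=1$ and only real simple zeros such that equality holds for $f\ne0$ if and only if, for some real $x_0$, the set $E$ is $[x_0-\frac m2,x_0+\frac m2]$ up to a null set and $f(z)$ is a constant multiple of $\varphi_{p,m}(z-x_0)$.
\end{theorem}

When $p=2$, the function $\varphi_{2,m}$ is the first prolate spheroidal wave function of Slepian and Pollak \cite{SP}. In that case \eqref{eq:main} is a conjecture of Donoho and Stark \cite{DS89}, who proved it for $m\le0.8$ in \cite{DS93}. It was settled in 2026 by Abreu and Speckbacher \cite{AS}, by an argument that uses the Hilbert space structure. We are not aware of earlier results of this kind for $p\neq 2$.

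We can also identify the constant and the extremal function. Let $\HH$ be the upper half-plane, and call any translate of
\[ T\coloneqq\big\{\zeta:\ |\re\zeta|<\tfrac\pi2,\ \re e^{i\zeta}\ge1\big\}=\big\{s+it:\ |s|<\tfrac\pi2,\ t\le\log\cos s\big\} \]
a \emph{tooth}. Given $0<\lambda<1$, put
\[ L\coloneqq\log\frac{\lambda}{1-\lambda},\qquad s_n\coloneqq\pi(1+pn),\qquad \Delta\coloneqq\C\setminus\Big((T+iL)\cup\bigcup_{n\ge0}(T\pm s_n)\Big). \]

\begin{theorem}\label{thm:map}
There is a unique conformal map $\Psi$ of $\HH$ onto $\Delta$ with $\Psi(-\bar z)=-\overline{\Psi(z)}$ and $\Psi(iy)/(iy)\to\pi p$ as $y\to\infty$. If $(-a,a)$ is the interval that corresponds to the boundary of $T+iL$, then $\lambda_p(2a)=\lambda$ and
\[ \varphi_{p,2a}(z)^p=\frac{c\,e^{-i\Psi(z)}}{(a^2-z^2)\Psi'(z)},\qquad z\in\HH, \]
for a constant $c>0$. Every $m>0$ equals $2a$ for exactly one $\lambda$.
\end{theorem}

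As $\lambda\to0$, the central tooth recedes to infinity, and what remains is a rotated copy of the domain found in \cite{ORS} for point evaluation. When $p=1$ and $\lambda=\frac12$, the domain is periodic and everything can be computed.

\begin{corollary}\label{cor:logan}
We have $\lambda_1(1)=\frac12$ and $\varphi_{1,1}(z)=\frac{\cos\pi z}{1-4z^2}$. Hence if $g$ in $L^1(\R)$ agrees with some $f$ in $PW^1$ outside a set of measure less than $1$, then $f$ is the unique best $L^1$ approximation to $g$ from $PW^1$. This fails for sets of measure $1$.
\end{corollary}

Logan \cite{Logan} proved such perfect recovery for sets of measure less than $\frac12$ (see also \cite{DS89,DL}), and the H\"ormander--Bernhardsson constant improves this to $1/(2\mathscr C_1)=0.924\ldots$. The point of the corollary is that the set is arbitrary; we claim no priority for the threshold $1$ for a single interval. Note that the reference sequence $n+\frac12$ of \cite{BORS1} is itself the sequence of positive zeros of one of our extremal functions. For large sets we get the following bound.

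\begin{corollary}\label{cor:exp}
If $f$ is in $PW^p$ and $|E|<\infty$, then $\|f\|_{L^p(E)}\le e^{\pi|E|/2}\|f\|_{L^p(\R\setminus E)}$. Moreover, $\log(1-\lambda_p(m))=-\frac{\pi pm}{2}+O(\log m)$ as $m\to\infty$.
\end{corollary}

Our last result is the sharp $L^p$ Remez inequality on the unit circle $\T$. The case of the supremum norm is due to Tikhonov and Yuditskii \cite{TY}; for $p=2$, see \cite{AS}.

\begin{theorem}\label{thm:poly}
Let $0<p<\infty$, $N\ge1$, and $0<m<2\pi$. Consider all sets $E\subset\T$ of length at most $m$ and all polynomials $P\ne0$ of degree at most $N$. Up to rotations, null sets, and constant factors, exactly one pair $(E,P)$ maximizes $\int_E|P|^p/\int_\T|P|^p$. For this pair, $E$ is an arc of length $m$ and $P$ has $N$ simple zeros on the complementary arc. If $p=1$ and $m=\frac{2\pi}{N+2}$, then the maximum is $\frac12$.
\end{theorem}

The proof of Theorem~\ref{thm:main} goes as follows. We first build a function $\varphi$ from $\Psi$; this step adapts the conformal map of \cite{ORS} and runs it in the opposite direction. From $\varphi$ we then construct a function $U$ such that $U(\log f)$ is superharmonic in $\HH$ for every normalized competitor $f$ with real zeros. Comparing its boundary values with its behavior at infinity gives \eqref{eq:main}, and an averaging argument disposes of nonreal zeros. The use of special superharmonic functions for sharp inequalities goes back to Pichorides \cite{Pich} and Ess\'en \cite{Essen}. The passage from $E$ to a level set is as in \cite{NT}.

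\section{The function \texorpdfstring{$\varphi$}{phi} obtained from a conformal map}\label{sec:map}

We fix $p$ and $\lambda$. The domain $\Delta$ is simply connected and symmetric about the imaginary axis, and $\Delta+it\subset\Delta$ for $t>0$. Let $\Psi\colon\HH\to\Delta$ be a conformal map with $\Psi(-\bar z)=-\overline{\Psi(z)}$ and $\Psi(iy)\to i\infty$ as $y\to\infty$. It is unique up to a dilation of $z$, which we fix below.

The teeth contribute one open analytic arc each to $\partial\Delta$. Consecutive arcs are separated by a single prime end, which is a corner or the bottom of a vertical channel. The crosscuts that rise vertically from $\pm s_n$ to height $n+|L|+1$ and are joined there horizontally define the prime end corresponding to $z=\infty$. By Carath\'eodory's theorem \cite[Ch.~2]{Pom} and reflection, there are numbers
\[ 0<a=\tau_0<\tau_1<\tau_2<\cdots,\qquad \tau_n\to\infty, \]
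such that $\Psi$ extends conformally across $I\coloneqq(-a,a)$ and across each $(\tau_n,\tau_{n+1})$. It maps these intervals, from left to right, onto the boundary arcs that belong to $T+iL$ and $T+s_n$, respectively. The crosscuts also show that $\re\Psi$ is bounded on bounded subsets of $\HH$.

\begin{lemma}\label{lem:psi}
The function $M\coloneqq i/\Psi'$ maps $\HH$ into $\HH$, and $\im\Psi$ has a positive superharmonic majorant.
\end{lemma}
\begin{proof}
For $t>0$, the positive harmonic function $\im\Psi^{-1}(\Psi(z)+it)$ exceeds $\im z$ on the imaginary axis. By the Herglotz representation, it is at least $\im z$ throughout $\HH$. Differentiating at $t=0$, we get $\im M\ge0$. The inequality is strict on the imaginary axis and therefore everywhere.

Write $\zeta=s+it$. Let $\omega$ be the harmonic measure of the line $t=1$ in the half-plane $t<1$ cut along the rays $\pm s_n+i(-\infty,0]$. Every real point lies within a bounded distance of these rays, so $\omega\le1-\varepsilon$ on $\R$ for some $\varepsilon>0$. Thus $\omega\le1-\varepsilon+\varepsilon t$ for $0\le t\le1$. If we extend $\omega$ by $1-\varepsilon+\varepsilon t$ for $t\ge1$, we therefore get a positive superharmonic function on $\Delta$, and $t\le1+\omega/\varepsilon$.
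\end{proof}

Using principal branches, we define $W$ in $\HH$ by
\begin{equation}\label{eq:W} pW(z)\coloneqq-i\Psi(z)-\log\Psi'(z)-\log(a^2-z^2)+\log c, \end{equation}
where $c>0$ is chosen so that $W(0)=0$. We also set
\begin{equation}\label{eq:F} \varphi\coloneqq e^W,\qquad F(z)\coloneqq i\lambda e^{i\Psi(z)+pW(z)}=\frac{\lambda c\,M(z)}{a^2-z^2}. \end{equation}

\begin{lemma}\label{lem:phi}
The function $\varphi$ extends to an even real entire function of exponential type that belongs to $L^p(\R)$. Its zeros are $\pm\tau_n$, $n\ge1$, and they are simple.
\end{lemma}
\begin{proof}
The tangent to $\partial T$ at the point with abscissa $s$ has argument $-s$. Hence $\re\Psi+\arg\Psi'$ equals $0$ on $I$ and $s_n$ on $(\tau_n,\tau_{n+1})$. The boundary values of $\arg(a^2-z^2)$ are $-\pi$ on $(a,\infty)$, so
\[ \im W=0\ \text{ on } I,\qquad \im W=-\pi n\ \text{ on }(\tau_n,\tau_{n+1}),\quad n\ge0. \]
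By Lemma~\ref{lem:psi}, $|\arg\Psi'|<\frac\pi2$, so $\im W$ is bounded on bounded sets. The reflection principle now shows that $W$ is analytic at $a$ and that $W(z)-\log(z-\tau_n)$ is analytic at $\tau_n$ for $n\ge1$. Since $W(-\bar z)=\overline{W(z)}$, the function $\varphi$ is even, real, and entire, with the stated zeros. By \eqref{eq:W} and Lemma~\ref{lem:psi}, it is of bounded type in $\HH$, and hence of exponential type by Krein's theorem \cite[Lect.~16]{Levin}.

On $\partial T$ we have $e^{i\zeta}=1+i\tan\re\zeta$. Consequently,
\begin{equation}\label{eq:Fb}
F=\begin{cases}(1-\lambda)|\varphi|^p\,\big(i-\tan\re\Psi\big)&\text{on } I,\\[2pt]
-\lambda|\varphi|^p\,\big(i-\tan(\re\Psi-s_n)\big)&\text{on }(\tau_n,\tau_{n+1}),\quad n\ge0.\end{cases}
\end{equation}
In particular, $c\im M(x)=(x^2-a^2)|\varphi(x)|^p$ for almost every $x>a$. Since $M$ maps $\HH$ into $\HH$, the function $\im M(x)/(1+x^2)$ is integrable, and so $\varphi$ is in $L^p(\R)$.
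\end{proof}

We recall some classical facts. Let $f$ be a real entire function of exponential type with $f(0)=1$ and $f'(0)=0$, whose zeros are real and unbounded in both directions. Let $W_f$ be the branch of $\log f$ in $\HH$ with $W_f(0)=0$. By Hadamard's factorization, $\im W_f'<0$ in $\HH$, and $\log|f|$ is strictly concave between consecutive zeros. Each such interval is folded by $W_f$ onto a ray $\{u+i\pi n:\ u\le u_n\}$ with $n$ in $\Z$, and the interval containing $0$ is folded onto $(-\infty,0]$. Let $S_f$ be the union of these rays. By the MacLane--Vinberg representation \cite{EY},
\begin{equation}\label{eq:comb} W_f \text{ maps $\HH$ conformally onto } \C\setminus S_f. \end{equation}
If $f$ is in $L^p(\R)$, then its type $\sigma$ is positive, the zeros are automatically unbounded in both directions, and
\begin{equation}\label{eq:asym} W_f(z)=-i\sigma z+o(|z|)\quad\text{as $z\to\infty$ nontangentially}, \end{equation}
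by the Nevanlinna representation in $\HH$ (see \cite[Lects.~14--17]{Levin}).

We now dilate $z$ so that $\varphi$ has type $\pi$. Since $\log|M(iy)|=O(\log y)$, we see from \eqref{eq:W} and \eqref{eq:asym} that this is the normalization $\Psi(iy)/(iy)\to\pi p$ of Theorem~\ref{thm:map}. We put
\[ m\coloneqq2a,\qquad \kappa\coloneqq\varphi(a)^p\in(0,1),\qquad h\coloneqq(\chi_I-\lambda)|\varphi|^p. \]
By \eqref{eq:Fb} and symmetry, $\im F=h$ almost everywhere on $\R$.

\begin{lemma}\label{lem:K}
We have $\int_I|\varphi|^p\,dx=\lambda\|\varphi\|_p^p$. The function
\[ K(z)\coloneqq F(z)-\frac\kappa\pi\log\frac{z-a}{z+a} \]
satisfies $K'=pW'F$, and $\im K$ is the Poisson integral of $h-\kappa\chi_I$.
\end{lemma}
\begin{proof}
By \eqref{eq:W},
\begin{equation}\label{eq:SC} \big(e^{i\Psi}\big)'=\frac{ic\,e^{-pW}}{a^2-z^2}. \end{equation}
Integrating, we find that $F$ tends to $0$ at $\pm\tau_n$ for $n\ge1$ and grows at most logarithmically at $\pm a$. Thus $M$ is continuous on $\HH\cup\R$, and its Herglotz representation reads
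\[ \lambda c\,M(z)=\alpha+\beta z+\frac1\pi\int_{\R}\Big(\frac1{x-z}-\frac x{1+x^2}\Big)(a^2-x^2)h(x)\,dx. \]
Since $(a^2-x^2)/(x-z)=(a^2-z^2)/(x-z)-(x+z)$, the function
\[ (a^2-z^2)\Big(F(z)-\frac1\pi\int_\R\frac{h(x)}{x-z}\,dx\Big) \]
is a polynomial of degree at most $1$. It tends to $0$ as $z\to\pm a$ vertically, so it vanishes identically. Hence $F$ is the Cauchy integral of $h$, which gives the assertion about $\im K$.

If $\beta>0$, then $\Psi'(iy)=O(1/y)$, which contradicts our normalization. So $\beta=0$ and $F(iy)=o(1/y)$. This means that $\int_\R h\,dx=0$, which is the first assertion.

Finally, \eqref{eq:SC} gives $F'=pW'F+\lambda c/(z^2-a^2)$. Therefore $F-\frac{\lambda c}{2a}\log\frac{z-a}{z+a}$ has derivative $pW'F$ and is continuous at $a$. Since $h$ drops by $\kappa$ at $a$, we must have $\frac{\lambda c}{2a}=\frac\kappa\pi$.
\end{proof}

\section{A superharmonic majorant}\label{sec:U}

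We write $w=u+iv$ and set
\[ G(u)\coloneqq\max(e^{pu}-\kappa,0)-\lambda e^{pu},\qquad b\coloneqq\log\varphi(a)<0, \]
with $G(-\infty)\coloneqq0$. The set $S\coloneqq S_\varphi$ consists of $(-\infty,0]$ and one \emph{side ray} on each line $v=\pi n$, $n\ne0$. In view of \eqref{eq:comb}, we may define
\[ U(w)\coloneqq\im K\big(W^{-1}(w)\big),\qquad w\in\C\setminus S. \]
By Lemma~\ref{lem:K}, $U$ is bounded and harmonic, and $U(\bar w)=U(w)$. Its boundary values from either side are $G(u)$ on $(-\infty,0]$ and $-\lambda e^{pu}$ on the side rays. Hence $U$ extends continuously to $\C$. The next lemma is the main step of the proof.

\begin{lemma}\label{lem:U}
The function $U$ has the following properties.
\begin{enumerate}
\item[(a)] It is superharmonic in $\C\setminus(-\infty,0]$, and it is not harmonic in any open set that meets a side ray.
\item[(b)] If $u\le0$ and $n$ is an integer, then $U(u+i\pi n)\ge G(u)$, with equality only if $u+i\pi n$ is in $S$.
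\item[(c)] If $\sigma>0$ and $w(y)=\sigma y+o(y)$, then $\pi y\,U(w(y))\to-\pi\kappa m/\sigma$ as $y\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The identity $K'=pW'F$ means that
\begin{equation}\label{eq:grad} U_u=p\im F(z),\qquad U_v=p\re F(z)\qquad\text{at } w=W(z). \end{equation}

(a) Let $n\ge1$, and take a point $u-i\pi n$ of a side ray other than its tip. It has two preimages $x_1<x_2$ in $(\tau_n,\tau_{n+1})$. Since $W'(x_1)>0>W'(x_2)$, the point $x_1$ corresponds to the upper side of the ray and $x_2$ to the lower side. By \eqref{eq:Fb} and \eqref{eq:grad}, the distributional Laplacian of $U$ has density
\[ U_v(\text{above})-U_v(\text{below})=p\lambda e^{pu}\big(\tan(\re\Psi(x_1)-s_n)-\tan(\re\Psi(x_2)-s_n)\big) \]
along the ray. This is negative, because $\re\Psi$ is increasing. The tip is a removable point since $U$ is continuous, and (a) follows by symmetry.

The first line of \eqref{eq:Fb} has the opposite sign. The same computation therefore shows that
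\begin{equation}\label{eq:sub} \text{$U$ is subharmonic, and not harmonic, near each point of $(b,0]$.} \end{equation}

(b) We first prove that for $n\ne0$ and all real $u$,
\begin{equation}\label{eq:low} U(u+i\pi n)\ge-\lambda e^{pu},\quad\text{with equality only on $S$}. \end{equation}
Let $n\ge1$ and suppose that $u-i\pi n=W(z)$ with $z$ in $\HH$. The function $\im W$ vanishes on the imaginary axis and decreases along horizontal lines. So $\re z>0$, and $-\pi<\arg(a^2-z^2)<0$. Put $\zeta\coloneqq\Psi(z)-s_n$. Taking imaginary parts in \eqref{eq:W}, we get
\begin{equation}\label{eq:arg} \re\zeta=-\pi-\arg\Psi'(z)-\arg(a^2-z^2), \end{equation}
whence $|\re\zeta|<\frac{3\pi}2$. In this strip, $\re e^{i\zeta}\ge1$ only on $T$, and $\zeta$ is not in $T$ because $\Psi(z)$ is in $\Delta$. Thus \eqref{eq:F} and \eqref{eq:grad} give
\[ U_u=-p\lambda e^{pu}\re e^{i\zeta}>-p\lambda e^{pu}. \]
So $U+\lambda e^{pu}$ vanishes on the side ray and increases strictly to the right of it. This proves \eqref{eq:low}, and with it (b) for $u\le b$.

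Since (b) is clear for $n=0$, it remains to treat $b<u\le0$ and $n\ge1$. Let $w^*\coloneqq\bar w+i\pi n$ be the reflection of $w$ in the line $v=\pi n/2$, and consider
\[ D(w)\coloneqq U(w)-U(w^*)\qquad\text{in }\ \Pi\coloneqq\{v>\pi n/2\}. \]
Let $Z$ be the set of $w$ in $\Pi$ for which $w^*$ lies on a side ray or in $(-\infty,b]$. For such $w$ we have $U(w^*)=-\lambda e^{pu}$, and $v$ is a positive multiple of $\pi$. Hence $D\ge0$ on $Z$ by \eqref{eq:low}. Clearly $D=0$ on $\partial\Pi$. By (a) and \eqref{eq:sub}, the bounded continuous function $D$ is superharmonic but not harmonic in the connected open set $\Pi\setminus Z$. The extended minimum principle \cite[Thm.~3.6.9]{Ran} and the strong minimum principle show that $D>0$ there. At the point $w=u+i\pi n$ of $\Pi\setminus Z$, this says that $U(u+i\pi n)>U(u)=G(u)$.

(c) By \eqref{eq:asym} and Rouch\'e's theorem, $W^{-1}(w(y))=i\sigma y/\pi+o(y)$. By Lemma~\ref{lem:K}, $\im K$ is the Poisson integral of an integrable function with integral $-\kappa m$. The claim follows by dominated convergence.
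\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:map}}\label{sec:proof}

We keep $\lambda$ fixed, with $m$ and $\varphi$ as above, and let $0<|E|\le m$. In the first two steps we show that
\begin{equation}\label{eq:goal} \int_E|f|^p\,dx\le\lambda\|f\|_p^p \end{equation}
for all $f$ in $PW^p$, and we determine the cases of equality.

\begin{proof}[Step 1: Functions with real zeros]
Suppose that $f$ is real, has only real zeros, and satisfies $f(0)=\|f\|_\infty=1$. Let $\sigma\le\pi$ be its type. The function $G(\log|f|)$ is continuous, bounded, and integrable on $\R$. Let $V$ be $U\circ W_f$ minus the Poisson integral of $G(\log|f|)$.

By \eqref{eq:comb}, $W_f$ omits $(-\infty,0]$. So $V$ is bounded and superharmonic in $\HH$ by Lemma~\ref{lem:U}(a). By Lemma~\ref{lem:U}(b), its boundary values are nonnegative off the zeros of $f$, and hence $V\ge0$. Lemma~\ref{lem:U}(c) and \eqref{eq:asym} now give
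\[ 0\le\lim_{y\to\infty}\pi yV(iy)=-\frac\pi\sigma\kappa m-\int_\R G(\log|f|)\,dx. \]
It follows that
\begin{equation}\label{eq:chain} \int_E|f|^p\,dx-\lambda\|f\|_p^p\le\kappa|E|+\int_\R G(\log|f|)\,dx\le\kappa\Big(|E|-\frac\pi\sigma m\Big)\le0, \end{equation}
which is \eqref{eq:goal}.

Suppose that equality holds throughout \eqref{eq:chain}. Then $\sigma=\pi$, $|E|=m$, $E=\{|f|^p>\kappa\}$ up to a null set, and $V(iy)=o(1/y)$. A positive superharmonic function in $\HH$ dominates a positive multiple of $\min(1,\log|\frac{z+i}{z-i}|)$, so $V\equiv0$. Thus $U\circ W_f$ is harmonic, and $S\subset S_f$ by Lemma~\ref{lem:U}(a). Its boundary values are $G(\log|f|)$, so $S_f\subset S$ by Lemma~\ref{lem:U}(b). Hence $W^{-1}\circ W_f$ is an automorphism of $\HH$. It is a translation by \eqref{eq:asym}, and it fixes $0$. We conclude that $f=\varphi$. Since $\{|\varphi|^p>\kappa\}$ contains $I$ and $|E|=|I|$, the set $E$ is $I$ up to a null set.
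\end{proof}

\begin{proof}[Step 2: Removal of nonreal zeros]
Put $Q(f)\coloneqq\int_E|f|^p\,dx-\Lambda_p(E)\|f\|_p^p$, so that $Q\le0$ on $PW^p$. Call $f\ne0$ \emph{extremal} if $Q(f)=0$. Functions with $\|f\|_p=1$ satisfy $|f(z)|^p\le\mathscr C_pe^{\pi p|\im z|}$. By Montel's theorem, dominated convergence on $E$, and Fatou's lemma, every maximizing sequence of such functions has a subsequence that converges locally uniformly to an extremal function.

Suppose that an extremal $f$ vanishes at $z_0=\xi+i\eta$ with $\eta\ne0$, and set
\[ f_\theta(z)\coloneqq f(z)\,\frac{(z-\xi)\cos\theta+\eta\sin\theta}{z-z_0}. \]
These functions are in $PW^p$, and for real $x$,
\[ \int_0^{2\pi}|f_\theta(x)|^p\,d\theta=|f(x)|^p\int_0^{2\pi}|\cos\theta|^p\,d\theta. \]
The continuous nonpositive function $\theta\mapsto Q(f_\theta)$ thus has mean $0$, so every $f_\theta$ is extremal. In other words, we may delete a nonreal zero, or move it to any real point, without losing extremality. (For $p=2$, compare \cite[Lem.~3.2]{AS}.)

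If $f$ had infinitely many nonreal zeros, we would obtain extremal functions of norm $1$ that vanish at $0$ to arbitrarily high order. This contradicts the compactness just noted. Hence $f=qg$, where $q$ is a polynomial without real zeros and $g$ is extremal with only real zeros. If $q$ is not constant, then $zg(z)$ is extremal as well.

The function $g(z)/\overline{g(\bar z)}$ is zero-free, of exponential type, and unimodular on $\R$, and $g$ tends to $0$ along $\R$. Therefore
\[ g(z)=Ce^{i\gamma z}g_0(z-x_0), \]
where $\gamma$ and $x_0$ are real, $g_0$ is as in Step 1, and $g_0$ has type at most $\pi-|\gamma|$. Step 1 gives $\Lambda_p(E)\le\lambda$, which is \eqref{eq:goal}.

If equality holds in \eqref{eq:goal} for some $f\ne0$, then $f$ is extremal and $\Lambda_p(E)=\lambda$. Step 1 shows that $g_0=\varphi$, so that $\gamma=0$, and that $E=x_0+I$ up to a null set. Thus every extremal function with only real zeros is a multiple of $\varphi(z-x_0)$. This cannot hold for both $g(z)$ and $zg(z)$, so $q$ is constant and $f$ is such a multiple. Conversely, these pairs $(E,f)$ give equality by Lemma~\ref{lem:K}.
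\end{proof}

\begin{proof}[Step 3: Every length occurs]
We have shown that $\lambda_p(m)=\lambda$ for the number $m=m(\lambda)$ of Section~\ref{sec:map}. In particular, $\lambda\mapsto m(\lambda)$ is injective. Now let $m_0>0$ be given and choose $\lambda\coloneqq\lambda_p(m_0)$. We have $0<\lambda<1$, because the supremum is attained. If $m_0<m(\lambda)$, then equality holds in \eqref{eq:goal} for a set of measure less than $m(\lambda)$, contrary to Step 2. If $m_0>m(\lambda)$, then testing with $\varphi$ gives $\lambda_p(m_0)>\lambda$. So $m_0=m(\lambda)$, and both theorems follow with $\varphi_{p,m}\coloneqq\varphi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:logan}]
If $p=1$ and $\lambda=\frac12$, then $\Delta=\C\setminus(T+\pi\Z)$. The automorphism $\Psi^{-1}(\Psi+\pi)$ of $\HH$ fixes $\infty$ and moves each of the intervals $\ldots,I,(\tau_0,\tau_1),\ldots$ to the next one. It is therefore the translation by $m$, and $\tau_n=(n+\frac12)m$. Hence $\varphi(z)=\cos(\pi z/m)/(1-4z^2/m^2)$, and $m=1$ because the type is $\pi$.

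If $g=f$ outside $E$ and $|E|<1$, then for every $f_1\ne0$ in $PW^1$,
\[ \|g-f-f_1\|_1-\|g-f\|_1\ge\int_{\R\setminus E}|f_1|\,dx-\int_E|f_1|\,dx>0. \]
On the other hand, $g=\chi_{[-1/2,1/2]}\varphi_{1,1}$ is as close to $\varphi_{1,1}$ as it is to $f=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Let $m=|E|>0$ and $\lambda=\lambda_p(m)$. By Theorem~\ref{thm:main}, $\int_E|f|^p\le e^L\int_{\R\setminus E}|f|^p$. We claim that $L\le\pi pm/2$, and we may assume that $L>0$. Let $\omega_1$ be the harmonic measure of $\partial(T+iL)$ in $\Delta$, and let $\omega_0$ be that of the segment $[0,iL]$ in $\HH\setminus[0,iL]$. By the maximum principle, $\omega_0\le\omega_1$ in $\Delta\cap\HH$. The maps $\sqrt{\zeta^2+L^2}$ and $\Psi^{-1}$ show that $\pi t\,\omega_0(it)\to2L$ and $\pi t\,\omega_1(it)\to\pi pm$ as $t\to\infty$. This proves the claim, and it also gives $1-\lambda_p(m)\ge\frac12e^{-\pi pm/2}$.

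For the opposite bound, fix an integer $k>1/p$ and take $f(z)=\sinc^k(\frac\pi k\sqrt{z^2-a^2})$, where $a=m/2$ and $\sinc z=(\sin z)/z$. The substitution $\xi=\sqrt{x^2-a^2}$ shows that $\int_{|x|>a}|f|^p\,dx$ is bounded uniformly in $a$, while $\|f\|_p^p\ge|f(0)|^p/\mathscr C_p\gg a^{-kp}e^{\pi pa}$ for $a\ge1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:poly}}

We repeat the argument with a periodic domain. Fix $\lambda$, put $\ell\coloneqq2\pi+\pi pN$, and set
\[ \Delta_N\coloneqq\C\setminus\Big(\Big((T+iL)\cup\bigcup_{n=0}^N(T+s_n)\Big)+\ell\Z\Big). \]

\begin{proof}[Step 1: The extremal polynomial]
Let $R$ be the Riemann map of the unit disc onto the starlike domain $\{0\}\cup\exp(2\pi i\Delta_N/\ell)$, with $R(0)=0$ and $R'(0)>0$. Then $\Psi(z)\coloneqq\frac{\ell}{2\pi i}\log R(e^{iz})$ is a symmetric conformal map of $\HH$ onto $\Delta_N$. It satisfies $\Psi(z+2\pi)=\Psi(z)+\ell$ and $\re\Psi'>0$. The teeth now correspond to $I=(-a,a)$ and to the intervals between the points $a=\tau_0<\dots<\tau_{N+1}=2\pi-a$.

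Define $W$, $\varphi$, and $F$ by \eqref{eq:W} and \eqref{eq:F}, with $a^2-z^2$ replaced by
\[ \cos z-\cos a=\tfrac12e^{-iz}\big(1-e^{i(z-a)}\big)\big(1-e^{i(z+a)}\big). \]
We use the continuous argument of this function that vanishes on the imaginary axis. It equals $0$ on $I$, $-\pi$ on $(a,2\pi-a)$, and $-2\pi$ on $2\pi+I$ and on the line $\re z=2\pi$. By the maximum principle,
\begin{equation}\label{eq:argN} -2\pi<\arg(\cos z-\cos a)<0\qquad\text{for } 0<\re z<2\pi. \end{equation}
As in Lemma~\ref{lem:phi}, $\varphi$ is even, real, and entire, with simple zeros $\tau_1,\dots,\tau_N$ modulo $2\pi$, and \eqref{eq:Fb} holds for $0\le n\le N$. Moreover, $W(z+2\pi)=W(z)-i\pi N$ and $\re W(z)=\frac N2\im z+O(1)$ as $\im z\to\infty$. Hence $e^{iNz/2}\varphi(z)$ is a polynomial of degree $N$ in $e^{iz}$.

As a function of $e^{iz}$, $F$ is analytic in the disc and vanishes at the origin. It is continuous up to the boundary, apart from two logarithmic singularities. So $\im F$ is the Poisson integral of its boundary values, which have mean $0$. That is,
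\[ \int_I|\varphi|^p\,dx=\lambda\int_{-\pi}^{\pi}|\varphi|^p\,dx. \]
Let $\kappa\coloneqq\varphi(a)^p$ and $m\coloneqq2a$, and put
\[ K(z)\coloneqq F(z)-\frac\kappa\pi\log\frac{\sin\frac{z-a}2}{\sin\frac{z+a}2}. \]
The logarithm has derivative $\sin a/(\cos a-\cos z)$, so $K'=pW'F$ as in Lemma~\ref{lem:K}. Also $\im K\to-\kappa m/(2\pi)$ as $\im z\to\infty$.
\end{proof}

\begin{proof}[Step 2: The majorant]
The function $U\coloneqq\im K\circ W^{-1}$ now has period $i\pi N$. It equals $G(u)$ on the rays $(-\infty,0]+i\pi N\Z$, and the remaining rays of $S$ are the side rays. The proofs of Lemma~\ref{lem:U}(a) and \eqref{eq:sub} are unchanged, and they show that $U$ is superharmonic off $(-\infty,0]+i\pi N\Z$.

Let $1\le n<N$. If $\im W(z)=-\pi n$, then $0<\re z<2\pi$. The analogue of \eqref{eq:arg}, together with \eqref{eq:argN}, still gives $|\re\zeta|<\frac{3\pi}2$. So \eqref{eq:low} holds whenever $N$ does not divide $n$.

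In the reflection argument, we replace $\Pi$ by the strip $\pi n/2<v<\pi(n+N)/2$. This strip contains the line $v=\pi n$ and none of the lines $v\in\pi N\Z$. Its reflection contains only one of the latter lines, namely $v=0$. By periodicity, $D$ vanishes on both edges of the strip. Hence Lemma~\ref{lem:U}(b) remains valid.
\end{proof}

\begin{proof}[Step 3: Conclusion]
Suppose first that $P$ has $N$ zeros on $\T$. After a rotation and multiplication by a constant, $f(z)\coloneqq e^{-iNz/2}P(e^{iz})$ is real, has only real zeros, and satisfies $f(0)=\|f\|_\infty=1$. By \eqref{eq:comb} and periodicity, $W_f$ omits $(-\infty,0]+i\pi N\Z$. The function $V$ of Section~\ref{sec:proof} is therefore a bounded nonnegative superharmonic function of $e^{iz}$ in the unit disc. Its value at the origin is
\[ \frac1{2\pi}\Big(-\kappa m-\int_{-\pi}^\pi G(\log|f|)\,dx\Big). \]
As in \eqref{eq:chain}, we get $\int_E|P|^p\le\lambda\int_\T|P|^p$ when $|E|\le m$. Equality forces $V\equiv0$, and then, as before, $f=\varphi$ and $E$ is the arc corresponding to $I$.

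Now fix $E$ and let $P$ be any polynomial that maximizes the ratio. Multiplying by a power of the variable, we may assume that it has degree $N$. Suppose that $P(\zeta_0)=0$ with $|\zeta_0|\ne1$. Then $|e^{ix}-\zeta_0|^p$ is a constant times the mean over $\theta$ of
\[ \big|\re\big(e^{i\theta}(e^{ix/2}-\zeta_0e^{-ix/2})\big)\big|^p=\big|\re\big((e^{i\theta}-\overline{\zeta_0}e^{-i\theta})e^{ix/2}\big)\big|^p. \]
This is a positive multiple of $|e^{ix}-\zeta_\theta|^p$, where $\zeta_\theta$ runs through all of $\T$. As in Section~\ref{sec:proof}, we may thus move $\zeta_0$ to any point of $\T$ and still have a maximizer. Doing so for all such zeros, we find that the maximum is at most $\lambda$. If it equals $\lambda$, then the uniqueness just proved shows that there were no zeros to move.

Finally, every $m$ in $(0,2\pi)$ occurs, by Step 3 of Section~\ref{sec:proof}. If $p=1$ and $\lambda=\frac12$, then $\Delta_N$ has period $\pi=\ell/(N+2)$. The map $R$ then commutes with the rotation by $2\pi/(N+2)$, so $m=2\pi/(N+2)$.
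\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} L. D. Abreu and M. Speckbacher, \emph{Optimal concentration in the Paley--Wiener space}, arXiv:2607.19192.
\bibitem{BORS1} A. Bondarenko, J. Ortega-Cerd\`a, D. Radchenko, and K. Seip, \emph{The H\"ormander--Bernhardsson extremal function: A preliminary study}, arXiv:2407.00970.
\bibitem{BORS2} A. Bondarenko, J. Ortega-Cerd\`a, D. Radchenko, and K. Seip, \emph{The H\"ormander--Bernhardsson extremal function}, Acta Math., to appear; arXiv:2504.05205.
\bibitem{BOS} A. Bondarenko, J. Ortega-Cerd\`a, and K. Seip, \emph{The zeros of point evaluation extremals in Paley--Wiener spaces}, arXiv:2610.19132.
\bibitem{BCOS} O. F. Brevig, A. Chirre, J. Ortega-Cerd\`a, and K. Seip, \emph{Point evaluation in Paley--Wiener spaces}, J. Anal. Math. \textbf{153} (2024), 595--670.
\bibitem{DL} D. L. Donoho and B. F. Logan, \emph{Signal recovery and the large sieve}, SIAM J. Appl. Math. \textbf{52} (1992), 577--591.
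\bibitem{DS89} D. L. Donoho and P. B. Stark, \emph{Uncertainty principles and signal recovery}, SIAM J. Appl. Math. \textbf{49} (1989), 906--931.
\bibitem{DS93} D. L. Donoho and P. B. Stark, \emph{A note on rearrangements, spectral concentration, and the zero-order prolate spheroidal wavefunction}, IEEE Trans. Inform. Theory \textbf{39} (1993), 257--260.
\bibitem{EY} A. Eremenko and P. Yuditskii, \emph{Comb functions}, Contemp. Math. \textbf{578} (2012), 99--118.
\bibitem{Essen} M. Ess\'en, \emph{A superharmonic proof of the M. Riesz conjugate function theorem}, Ark. Mat. \textbf{22} (1984), 241--249.
\bibitem{HB} L. H\"ormander and B. Bernhardsson, \emph{An extension of Bohr's inequality}, Boundary Value Problems for Partial Differential Equations and Applications, Masson, Paris, 1993, pp.~179--194.
\bibitem{Levin} B. Ya. Levin, \emph{Lectures on Entire Functions}, Amer. Math. Soc., Providence, RI, 1996.
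\bibitem{Logan} B. F. Logan, \emph{Properties of High-Pass Signals}, Ph.D. thesis, Columbia University, 1965.
\bibitem{NT} F. Nicola and P. Tilli, \emph{The Faber--Krahn inequality for the short-time Fourier transform}, Invent. Math. \textbf{230} (2022), 1--30.
\bibitem{ORS} J. Ortega-Cerd\`a, D. Radchenko, and K. Seip, \emph{Paley--Wiener extremals via conformal maps}, arXiv:2612.21879.
\bibitem{Pich} S. K. Pichorides, \emph{On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44} (1972), 165--179.
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, Berlin,
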